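\documentclass[reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\De}{\Delta}
\newcommand{\na}{\nabla}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\lp}{\preccurlyeq}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{definition}
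\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Bubbling of the biharmonic map heat flow]{The biharmonic map heat flow in dimension four: bubbling at all times and continuity at singular times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the heat flow of extrinsic biharmonic mappings from a closed Riemannian four-manifold into a closed submanifold $N$ of Euclidean space. We prove that the energy controls the critical Besov norm $B^2_{2,q}$ of the solution, uniformly in time and across singular times. This holds for every $q>1$, and for every $q>1/2$ if $N$ is a sphere or another homogeneous submanifold. As a consequence, for every target, every sequence of times has a subsequence along which the flow splits in the energy norm into a weak limit and finitely many bubbles. For homogeneous targets the splitting holds in the uniform norm, and the weak limit at a finite singular time is continuous. The main tool is a quantitative Sard theorem for the bienergy which is uniform over all bubble trees.
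\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction}

\subsection{Background and motivation}

The gradient flow of a scale invariant energy may lose compactness by concentration, and one wants to describe the solution when this happens. The model case is the harmonic map heat flow on a surface. By the work of Struwe \cite{St}, Ding and Tian \cite{DT}, Qing and Tian \cite{QT} and others, the flow splits into a weak limit and finitely many harmonic spheres along \emph{suitably chosen} times, namely times at which the rescaled tension field is small.

Two questions lie beyond this elliptic analysis. The first is whether the splitting holds along all sequences of times. The second is whether the weak limit at a finite singular time is continuous and attached to the bubbles without necks. Topping \cite{To} showed that continuity can fail for a smooth target, and proposed the following.

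\begin{conjecture*}
If the target is real analytic, then the weak limit of the harmonic map heat flow at a finite singular time is continuous.
\end{conjecture*}

Jendrej, Lawrie and Schlag \cite{JLS} answered the first question, in the energy norm, for mappings $\R^2\to S^2$. Their proof uses the local energy inequality and the fact that bubble energies are multiples of $4\pi$. The conjecture was confirmed by Waldron \cite{Wal} for the target $S^2$, and by Rupflin, Waldron and Woodward \cite{RWW} when only isolated bubbles form. Both proofs rest on weighted \L ojasiewicz inequalities.

In dimension four, the role of the Dirichlet energy is played by the bienergy
\[
E(u)=\int_M|\De u|^2\,dv_g,\qquad u\colon M^4\to N\subset\R^m.
\]
Its heat flow was introduced by Lamm \cite{La}. Gastel \cite{Ga} and Wang \cite{W07} constructed global solutions with finitely many singular times, and Liu and Yin \cite{LY2} showed that singular times do occur. The flow is one of the main reasons for studying the inhomogeneous Lamm--Rivi\`ere system \cite{LR}, whose $L^p$ theory was developed by Guo, Xiang and Zheng \cite{GXZ} with bubble analysis in view. For sequences of exact or approximate biharmonic mappings, the energy identity is due to Hornung and Moser \cite{HM}, Wang and Zheng \cite{WZ} and Laurain and Rivi\`ere \cite{LaR}. The absence of necks was proved in \cite{BL,LY1,LY2}; see \cite{CZ} for curved domains. When applied to the flow, as in \cite[Theorem 1.3]{WZ}, these results again concern suitably chosen times only.

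As far as we know, both questions have remained open for the fourth order flow without symmetry assumptions, even when $N$ is a sphere. In this paper we answer the first for all targets and the second for all homogeneous targets. There is no restriction on the energy or on the bubble tree.

\subsection{Main results}

Let $(M,g)$ be a closed connected Riemannian four-manifold and $N\subset\R^m$ a closed smooth submanifold. Fix $\Pi\in C_c^\infty(\R^m,\R^m)$ which agrees with the nearest point projection near $N$. For $p\in N$, the derivative $\Pi'(p)$ is the orthogonal projection onto $T_pN$. The flow is
\begin{equation}\label{flow}
\partial_tu=-\tau(u),\qquad \tau(u)=\Pi'(u)\De^2u.
\end{equation}

Let $0<T_*\le\infty$. A \emph{solution with energy at most $\La$} is a locally absolutely continuous curve $u\colon[0,T_*)\to L^2(M,\R^m)$ such that $u(t)\in W^{2,2}(M,N)$ and $E(u(t))\le\La$ for all $t$, and such that the following holds on a set of times of full measure: $u(t)\in W^{4,2}$, equation \eqref{flow} is satisfied, and
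\begin{equation}\label{energy}
E(u(t))+2\int_s^t\|\partial_tu\|_2^2\le E(u(s))\qquad\text{for }s<t.
\end{equation}
This class contains smooth solutions on their maximal interval and the global solutions of \cite{Ga,W07}. If $T_*<\infty$, we write $u(T_*)$ for the $L^2$ limit of $u(t)$.

We call $N$ \emph{homogeneous} if a closed subgroup of $O(m)$ acts transitively on it. Examples are spheres, compact Lie groups, Stiefel manifolds and Grassmannians in their standard embeddings. Every compact Riemannian homogeneous space has an isometric embedding of this kind \cite{Mo}. Put
\[
\gamma=\begin{cases}3/2&\text{if $N$ is homogeneous},\\ 1&\text{otherwise}.\end{cases}
\]

Let $P_0$ and $P_k$, $k\ge1$, be the spectral projections of $-\De$ for the intervals $[0,1]$ and $(4^{k-1},4^k]$. The Besov space $B^2_{2,q}(M)$ is defined by the finiteness of
\[
[f]_q=\Big(\sum_{k\ge0}\|\De P_kf\|_2^q\Big)^{1/q}.
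\]
Thus $[u]_2^2=E(u)$, while $[f]_1<\infty$ implies that $f$ is continuous. Our first theorem says that the flow cannot spread its energy over many scales.

\begin{theorem}[Uniform Besov estimate]\label{thm:besov}
Let $q>2-\gamma$ and $t_*>0$. There exists $C=C(M,N,\La,q,t_*)$ such that every solution with energy at most $\La$ satisfies
\[
[u(t)]_q\le C\qquad\text{for all }t\in[t_*,T_*).
\]
\end{theorem}

A \emph{bubble} is a nonconstant smooth biharmonic mapping $\om\colon\R^4\to N$ with $D^2\om\in L^2$ and $D\om\in L^4$. It has a limit $\om(\infty)$; see Section \ref{sec:bubbles}. Fix a smooth radial cut-off function $\chi_0$, equal to one near the origin and supported within the injectivity radius of $M$. Given $x\in M$, an orthonormal frame at $x$ and $\la>0$, define $\om[x,\la]\colon M\to\R^m$ by
\[
\om[x,\la](\exp_x\xi)=\chi_0(\xi)\big(\om(\xi/\la)-\om(\infty)\big),
\]
extended by zero.

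\begin{theorem}[Bubbling at all times]\label{thm:bubbles}
Let $N$ be arbitrary, let $u$ be a solution with energy at most $\La$, and let $t_n\in(0,T_*)$ be any sequence with $t_n\to T\in(0,T_*]$. After passing to a subsequence, $u(t_n)$ converges weakly in $W^{2,2}$ to a mapping $u_*$, and there are bubbles $\om_1,\dots,\om_J$ with $J\ge0$, points $x_n^j\in M$ and scales $\la_n^j\to0$ such that
\begin{equation}\label{orth}
\frac{\la_n^i}{\la_n^j}+\frac{\la_n^j}{\la_n^i}+\frac{\dist(x_n^i,x_n^j)}{\la_n^i}\to\infty\qquad(i\ne j)
\end{equation}
and
\begin{equation}\label{rem}
r_n:=u(t_n)-u_*-\sum_{j=1}^J\om_j[x_n^j,\la_n^j]\to0\qquad\text{in }W^{2,2}(M).
\end{equation}
In fact $[r_n]_q\to0$ for every $q>2-\gamma$. Moreover,
\[
\lim_{n\to\infty}E(u(t_n))=E(u_*)+\sum_{j=1}^JE(\om_j).
\]
If $T<\infty$, then $u_*=u(T)$ and $\la_n^j=o(|T-t_n|^{1/4})$. If $T=\infty$, then $u_*$ is weakly biharmonic.
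\end{theorem}

Theorem \ref{thm:bubbles} is the fourth order counterpart of \cite[Theorem 1]{JLS}, but it needs no knowledge of the bubbles or of their energies. For homogeneous targets the exponent $q=1$ is admissible, and we obtain the conclusion of Topping's conjecture for the flow \eqref{flow}.

\begin{theorem}[Continuity and absence of necks]\label{thm:cont}
Let $N$ be homogeneous and let $u$ be a solution with energy at most $\La$. Then $u(T)$ is continuous on $M$ for every finite $T\in(0,T_*]$, including the singular times. Moreover, at finite as well as at infinite time, the remainder in \eqref{rem} tends to zero uniformly on $M$.
\end{theorem}

These results rest on a static statement, whose simplest form is the following. We write $\T=\R^4/\mathbb Z^4$ for the flat torus.

\begin{theorem}[Near-critical values]\label{thm:sard}
Let $N$ be arbitrary and $\La,\ep>0$. There exists $C=C(N,\La,\ep)$ such that, for $0<\de<1$, the set
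\[
\{E(u):u\in W^{4,2}(\T,N),\ E(u)\le\La,\ \|\tau(u)\|_2\le\de\}
\]
can be covered by $C\de^{-\ep}$ intervals of length $\de$.
\end{theorem}

\begin{remark}
We do not prove that the bubbles or their centres are independent of the sequence of times. Nor do we prove Theorem \ref{thm:cont} for general real analytic targets. Topping's example suggests that $q>1$ is the optimal range for general smooth targets, but we have no fourth order example.
\end{remark}

\subsection{Strategy of the proof}

The second order arguments localize the flow in space. This is the main obstacle here. We have no analogue of Struwe's monotonicity formula, and the local energy inequality for \eqref{flow} contains third derivatives which the energy does not control. In particular, we cannot confine a bubble to a parabolic neighbourhood of one point. We localize in frequency instead, which is insensitive to the motion of the bubbles. There are three steps.

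\begin{enumerate}
\item We bound the set of near-critical values of $E$. At accuracy $\de$, necks longer than $C\log(1/\de)$ can be cut. On the remaining bubble trees, a finite dimensional reduction loses only powers of $\log(1/\de)$. Yomdin's quantitative Sard theorem \cite{Y} tolerates such a loss.
\item We compare $u(t)$ at frequency $2^k$ with the solution at a good time near $t-16^{-k}$. Up to a quadratic error, the energy of the latter above frequency $2^k$ is a sum of near-critical values. Up to the same error it decreases with $k$, at least by the energy of $u(t)$ at frequency $2^k$. Since near-critical values are scarce, few frequencies can carry energy. For homogeneous targets, a gauge transformation improves the accuracy from $\de$ to $\de^{3/2}$.
\item Once Theorem \ref{thm:besov} is known, it suffices to prove \eqref{rem} at one frequency at a time, where the problem is elliptic.
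\end{enumerate}

Several ingredients are borrowed. The reduction in (1) is modelled on Simon's \cite{Si83}. The neck estimate is a version of those in \cite{LY1,LY2}. The choice of frequencies in (2) is a form of Tao's frequency envelopes \cite{Tao}, and the use of Noether's theorem for homogeneous targets follows H\'elein \cite{He}. The extraction of bubbles in (3) is the usual profile decomposition \cite{Ge}.

Section \ref{sec:prelim} collects auxiliary results, and Section \ref{sec:neck} contains the neck estimates. Theorem \ref{thm:sard} is proved in Section \ref{sec:sard}, Theorem \ref{thm:besov} in Section \ref{sec:besov}, and Theorems \ref{thm:bubbles} and \ref{thm:cont} in Section \ref{sec:bubbles}.

We write $A\lesssim B$ if $A\le CB$, where $C$ depends only on $M$, $N$ and the bounds and exponents fixed in the statement at hand. We write $A\approx B$ if $A\lesssim B\lesssim A$. Coordinate derivatives are denoted by $D$. On $\R^4$ and $\T$, the symbols $\De$, $\tau$, $E$ refer to the flat metric $g_0$, and a subscript indicates another metric.

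\section{Preliminaries and auxiliary results}\label{sec:prelim}

\subsection{Function spaces and scaling}

In dimension four we have Agmon's inequalities $\|f\|_\infty^2\lesssim\|f\|_2\|f\|_{W^{4,2}}$ and $\|\na f\|_\infty^2\lesssim\|f\|_{W^{2,2}}\|f\|_{W^{4,2}}$. For $f$ of mean zero they give
\begin{equation}\label{bern}
\|P_kf\|_\infty+2^{-k}\|\na P_kf\|_\infty\lesssim\|\De P_kf\|_2,\qquad \|f\|_{C^0}\lesssim[f]_1.
\end{equation}
Elliptic estimates and integration by parts give
\begin{equation}\label{glob}
\|\na^2f\|_2\lesssim\|\De f\|_2,\qquad\|\na f\|_4^2\lesssim\|f\|_\infty\|\De f\|_2.
\end{equation}

Let $M_k=(M,4^kg)$. The norms in \eqref{glob} are the same on $M$ and on $M_k$, whereas
\[
\|f\|_{L^2(M_k)}=4^k\|f\|_{L^2(M)},\qquad\|\tau(u)\|_{L^2(M_k)}=4^{-k}\|\tau(u)\|_{L^2(M)}.
\]
On $M_k$, the operators $P_{\le k}=\sum_{j\le k}P_j$ and $P_{>k}=1-P_{\le k}$ are the spectral projections of $-\De$ for $[0,1]$ and $(1,\infty)$.

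\subsection{The local estimate}

For $v\in W^{4,2}$ with values in $\R^m$, set
\[
Q_g(v)=\De_g^2(\Pi\circ v)-\Pi'(v)\De_g^2v.
\]
If $u$ takes values in $N$, then $\De_g^2u=\tau_g(u)+Q_g(u)$. In coordinates, $Q_g(v)$ is a sum of terms
\begin{equation}\label{terms}
a(x)\,\Pi^{(l)}(v)(D^{j_1}v,\dots,D^{j_l}v),\qquad l\ge2,\quad j_i\ge1,\quad\sum_ij_i\le4,
\end{equation}
where $a$ is determined by $g$ and its first two derivatives. In covariant form,
\begin{equation}\label{Qcov}
Q_g(v)=4\,\Pi''(v)(\na v,\na\De v)+O\big(|\na^2v|^2+|\na v|^4+|\Ric||\na v|^2\big).
\end{equation}
The following a priori estimate is the elementary case of the $L^p$ theory in \cite{GXZ,LaR,WZ}.

\begin{lemma}\label{lem:local}
There exists $\ep_0>0$ with the following property. Let $g$ be a metric on $B_2\subset\R^4$ with $\|g-g_0\|_{C^4}\le\ep_0$, and let $u\in W^{4,2}(B_2,N)$ satisfy $\|Du\|_{L^4(B_2)}\le\ep_0$. Then, for every $p\in\R^m$,
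\begin{align}
\|Q_g(u)\|_{L^2(B_1)}&\lesssim\|Du\|_{L^4(B_1)}\|Du\|_{W^{3,2}(B_1)},\label{Qest}\\
\|u-p\|_{W^{4,2}(B_1)}&\lesssim\|u-p\|_{L^2(B_2)}+\|\tau_g(u)\|_{L^2(B_2)}.\label{loc}
\end{align}
\end{lemma}

\begin{proof}
On $B_1$, the Gagliardo--Nirenberg inequality gives
\[
\|D^ju\|_{8/j}\lesssim\|Du\|_4^{1-j/4}\|Du\|_{W^{3,2}}^{j/4},\qquad j=1,2,3.
\]
Together with \eqref{terms} and H\"older's inequality, this proves \eqref{Qest}. Now rescale any ball $B_s(x)\subset B_2$ to unit size, and use \eqref{Qest}, the interior estimate for $\De_g^2$ and interpolation. We find
\[
s^4\|D^4u\|_{L^2(B_{s/2}(x))}\le C\ep_0s^4\|D^4u\|_{L^2(B_s(x))}+C\big(\|u-p\|_{L^2(B_2)}+\|\tau_g(u)\|_{L^2(B_2)}\big).
\]
For small $\ep_0$, the absorption lemma of \cite[Section 2.8]{Si96} removes the first term on the right, and \eqref{loc} follows.
\end{proof}

\subsection{Inner variations}

Let $u\in W^{4,2}$ take values in $N$, and let $X$ be a smooth compactly supported vector field. The derivative of $E_g$ at $u$ under the inner variation generated by $X$ is
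\begin{equation}\label{inner}
\begin{aligned}
I_g(u;X)&=2\int\tau_g(u)\cdot\na_Xu\,dv_g\\
&=\int\Big(4\De u\cdot\langle\na X,\na^2u\rangle+2\De u\cdot\na_{\De X+\Ric X}u-|\De u|^2\dv X\Big)dv_g.
\end{aligned}
\end{equation}
Indeed, $\na_Xu$ is tangent to $N$, so $\tau_g(u)$ may be replaced by $\De_g^2u$; then one integrates by parts. We write $I=I_{g_0}$. For a constant metric, the last integrand vanishes on every open set where $X$ is constant or $X(x)=x$.

\subsection{Yomdin's theorem}

We use the scalar case of \cite[Theorem 1.1]{Y}; see also \cite{YC}.

\begin{proposition}[Yomdin]\label{prop:yomdin}
Let $d\ge1$ and $r\ge2$ be integers, and let $f$ be a real function on the closed unit ball of $\R^d$ with $\|f\|_{C^r}\le1$. For $0<\eta<1$, the set $f(\{|Df|\le\eta\})$ can be covered by $C(d,r)\eta^{-d/r}$ intervals of length $\eta$.
\end{proposition}

\section{Control of necks via decay estimates}\label{sec:neck}

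\subsection{Decay on an annulus}

For $j\in\mathbb Z$, put
\[
A_j=\{2^j\le|x|\le2^{j+1}\},\qquad e_j(u)=\sum_{l=1}^42^{j(l-2)}\|D^lu\|_{L^2(A_j)}.
\]

\begin{lemma}\label{lem:neck}
Given $\La$, there exist $\ep_1\in(0,\ep_0]$ and $c\in(0,\frac12]$ with the following property. Let $g$ be a metric on $B_1$ and $u\in W^{4,2}(B_1,N)$, with
\begin{equation}\label{bounds}
\|g-g_0\|_{C^4}\le\ep_1,\qquad\|D^2u\|_2+\|Du\|_4+\|\tau_g(u)\|_2\le\La.
\end{equation}
Let $j_-\le j_+\le-2$, and suppose that $\|Du\|_{L^4(B_{|x|/10}(x))}\le\ep_1$ for all $x\in A_{j_-}\cup\dots\cup A_{j_+}$. Then
\[
e_j(u)\lesssim2^{-c(j-j_-)}+2^{-c(j_+-j)}\qquad\text{for }j_-\le j\le j_+.
\]
\end{lemma}

\begin{proof}
Lemma \ref{lem:local} and Poincar\'e's inequality give $e_j\lesssim\ep_1+4^j$ in this range. We claim that, for a suitable integer $R$ and small $\ep_1$,
\begin{equation}\label{three}
e_j\le\tfrac12\max_{|i-j|\le R}e_i+R\,2^{j/2}\qquad\text{for }j_-+R\le j\le j_+-R.
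\end{equation}

Otherwise there are counterexamples $(u_n,g_n,j_n)$ with $R=n$ and $\ep_1\to0$. Let $\kappa_n$ be the maximum in \eqref{three}. Then
\[
n2^{j_n/2}\le e_{j_n}\le\kappa_n\le2e_{j_n}\to0,
\]
because $j_n\le-n$. Let $v_n=\kappa_n^{-1}(u_n(2^{j_n}\cdot)-p_n)$, with $p_n$ chosen so that $v_n$ has mean zero on $A_0$. The sequence $v_n$ is bounded in $W^{4,2}_{\rm loc}(\R^4\setminus\{0\})$. In its equation, the bitension term is $O(4^{j_n}/\kappa_n)$ and the nonlinear term is $O(\kappa_n)$, locally in $L^2$. Hence $\De^2v_n\to0$ in $L^2_{\rm loc}$. By interior estimates, a subsequence converges strongly in $W^{4,2}_{\rm loc}$ to a biharmonic function $v$ with $e_0(v)\ge\frac12$ and $e_i(v)\le1$ for all $i$. In particular $|Dv|\lesssim1/|x|$.

The spherical harmonic components of $v$ of degree $l\ge1$ are combinations of $r^{\pm l}$ and $r^{\pm(l+2)}$, where $r=|x|$. The radial component is a combination of $1$, $\log r$ and $r^{\pm2}$. Therefore $v=a+b\log r$ with $b\ne0$.

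Let $X=\chi(r)x$, where $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. By the first line of \eqref{inner}, the inner variation of $u_n(2^{j_n}\cdot)$ along $X$, for the rescaled metric, is $O(4^{j_n})$. On $B_2$ this metric differs from the constant metric $g_n(0)$ by $O(2^{j_n})$ in $C^2$. Thus
\[
|I_{g_n(0)}(u_n(2^{j_n}\cdot);X)|\lesssim2^{j_n}\le\kappa_n^2/n^2.
\]
For the constant metric, the last integrand in \eqref{inner} vanishes outside $A_0$. Dividing by $\kappa_n^2$ and passing to the limit, we see that this integrand, evaluated on $v$, has integral zero. But it equals $|b|^2r^{-4}(8r\chi'+4r^2\chi'')$, whose integral is $-8\pi^2|b|^2$. This contradiction proves \eqref{three}.

Choose $c\le\frac12$ with $2^{cR}\le\frac32$, and put $w_j=2^{-c(j-j_-)}+2^{-c(j_+-j)}$. Note that $w_j\ge2^{j/2}$. Let $K=\max_je_j/w_j$. If the maximum is attained within distance $R$ of $j_-$ or $j_+$, then $K\lesssim1$. Otherwise \eqref{three} gives $K\le\frac34K+R$.
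\end{proof}

\subsection{Configurations}

We encode a bubble tree on $\T$ by its points and scales. Write $|x-y|$ for the distance on $\T$, which has diameter one. A \emph{configuration of size $L$} consists of a nonempty family of at most $L$ points $x_i\in\T$, radii $r_i\in(0,1]$, and a set $S\subset(0,2]$ with at most $L$ elements. We require that $S$ contains $1$ and all the numbers $r_i+|x_i-x_j|$, including those with $i=j$. Define
\[
\rho(x)=\min_i\,(r_i+|x-x_i|),\qquad\si(x)=\dist(\log\rho(x),\log S),\qquad d\mu=\rho^{-4}dx.
\]
One should think of $\rho$ as the local scale and of $\si$ as the depth inside a neck. The following facts hold, with constants depending on $L$.

\begin{itemize}
\item[(C1)] The function $\rho$ is $1$-Lipschitz, and $\rho\le4e^{-\si}$ because $1\in S$. For every $s>0$ we have $\mu\{s\le\rho\le2s\}\lesssim1$. Hence $\int_{\{\si\ge K\}}e^{-a\si}d\mu\le C_ae^{-aK}$ for $a>0$ and $K\ge0$.
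\item[(C2)] If $\dist(\log s,\log S)\ge2$, $r_i<s$ and $|x-x_i|=s$, then $s/2\le\rho(x)\le2s$. Indeed, each $r_j+|x_j-x_i|$ is at most $s/7$ or at least $7s$.
\item[(C3)] Suppose that $\si(x)\ge3$ and $\rho(x)=r_i+|x-x_i|$. Let $s_-<\rho(x)<s_+$ be the neighbouring elements of $S$, so that $r_i\le s_-$ and $s_+\le1$. Then $x$ lies in the annulus $\{e^2s_-\le|y-x_i|\le e^{-2}s_+\}$, on which (C2) applies. In particular, a radial segment with $\int ds/\rho\lesssim\si(x)$ joins $x$ to the set $\{\si\le3\}$.
\end{itemize}

The \emph{cell} at $x$ is the ball $\mathsf B_x=B_{\rho(x)/10}(x)$. We use the scale invariant quantities
\[
|\phi|_x=\sum_{l=1}^4\rho(x)^{l-2}\|D^l\phi\|_{L^2(\mathsf B_x)},\qquad|f|_x^*=\rho(x)^2\|f\|_{L^2(\mathsf B_x)}.
\]
By Sobolev's embedding, $\rho|D\phi|\lesssim|\phi|_x$ on $\mathsf B_x$. By Fubini's theorem, for $\Omega\subset\T$,
\begin{equation}\label{fubini}
\|f\|_1\lesssim\int|f|^*_x\,d\mu,\qquad\int_\Omega\big(|D^2\phi|^2+\rho^{-2}|D\phi|^2\big)\lesssim\int_{\{x:\,\mathsf B_x\cap\Omega\ne\emptyset\}}|\phi|_x^2\,d\mu.
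\end{equation}

\begin{lemma}\label{lem:config}
Given $\La$, there exist $\ep_1\in(0,\ep_0]$, $c\in(0,\frac12]$ and $L$ with the following property. If a metric $g$ and a mapping $u\in W^{4,2}(\T,N)$ satisfy \eqref{bounds} on $\T$, then there is a configuration of size $L$ such that
\[
\|Du\|_{L^4(B_{\rho(x)/3}(x))}\le\ep_1\quad\text{and}\quad|u|_x\le Le^{-c\si(x)}\qquad\text{for all }x\in\T.
\]
\end{lemma}

\begin{proof}
Take $\ep_1$ and $c$ from Lemma \ref{lem:neck}, with $\La$ enlarged so that it applies to the lifts of $u$ to unit balls. Let $r(x)$ be the largest $r\le\frac1{10}$ with $\|Du\|_{L^4(B_r(x))}\le\ep_1$. This function is positive and $1$-Lipschitz.

Choose points successively: $x_i$ minimizes $r$ on the closed set of those $x$ with $|x-x_j|\ge r(x)+r(x_j)$ for all $j<i$. Put $r_i=r(x_i)$. The balls $B_{r_i}(x_i)$ are disjoint, and each has radius $\frac1{10}$ or satisfies $\int|Du|^4=\ep_1^4$. So the process stops after a bounded number of steps. Let $S$ consist of $1$ and the numbers $r_i+|x_i-x_j|$.

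Given $x$, let $i$ be the first index with $|x-x_i|<r(x)+r_i$. Then $x$ was a candidate at step $i$, so $r_i\le r(x)$ and $\rho(x)\le3r(x)$. This is the first assertion. By Lemma \ref{lem:local}, it implies $|u|_x\lesssim1$ for all $x$. If $\si(x)\ge10$, apply Lemma \ref{lem:neck} to the annulus in (C3). Its smallness hypothesis holds by (C2), and we obtain $|u|_x\lesssim e^{-c\si(x)}$.
\end{proof}

\section{Near-critical values of the bienergy}\label{sec:sard}

We need a class of almost critical mappings which is stable under cutting necks. Let $\cC_{L,c}(\eta)$ be the set of $u\in W^{4,2}(\T,N)$ for which there is a configuration of size $L$ such that:
\begin{itemize}
\item[(a)] $|u|_x\le Le^{-c\si(x)}$ for all $x$;
\item[(b)] $|\tau(u)|_x^*\le\eta$ for all $x$;
\item[(c)] $|I(u;X)|\le\eta\|X\|_\rho$ for all smooth vector fields $X$, where
\[
\|X\|_\rho=\sup_\T\big(|DX|+\rho|D^2X|\big).
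\]
\end{itemize}

\begin{proposition}\label{prop:sard}
Let $L,c,\ep>0$. There exists $C=C(N,L,c,\ep)$ such that, for $0<\eta<1$, the set $E(\cC_{L,c}(\eta))$ can be covered by $C\eta^{-\ep}$ intervals of length $\eta$.
\end{proposition}

By (a), (C1) and \eqref{fubini}, the energy is bounded on $\cC_{L,c}(\eta)$. We may therefore assume throughout this section that $\eta$ is small. Put $\ell=\log(1/\eta)$.

\subsection{Cutting long necks}

\begin{lemma}\label{lem:cut}
There exist $L'$, $K$ and $C$, depending only on $N$, $L$ and $c$, such that every $u\in\cC_{L,c}(\eta)$ satisfies
\[
E(u)=\sum_\alpha E(u_\alpha)+O(\eta^2)
\]
for at most $L^2$ mappings $u_\alpha\in\cC_{L',c}(C\eta)$, whose configurations have all radii at least $\eta^K$.
\end{lemma}

\begin{proof}
Put $H=\ell/c$, and consider the components $[s',s]$ of
\[
\{s>0:\dist(\log s,\log S)\le H\}.
\]
There are at most $L$ of them, and $e^{2H}\le s/s'\le e^{2LH}$. The top component contains $1$. We call every endpoint, except the largest, a \emph{cut radius}.

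Let $s$ be a cut radius. The points $x_i$ with $r_i<s$ form clusters of diameter at most $e^{-H}s$, at mutual distances at least $(e^H-1)s$. Choose a point $z$ in each cluster and call $B_s(z)$ an \emph{$s$-ball}. Then $\rho\le2s$ on the $s$-balls, and $\rho\ge s/2$ outside them. By (C2), $\rho\approx s$ on $B_{8s}(z)\setminus B_{s/8}(z)$. So (a) gives a point $p\in N$ with
\begin{equation}\label{cutsmall}
\|u(z+s\,\cdot)-p\|_{W^{4,2}(B_8\setminus B_{1/8})}\lesssim e^{-cH}=\eta.
\end{equation}

For each component $[s',s]$ and each $s$-ball $B_s(z)$, let $\Omega$ be $B_s(z)$ with all $s'$-balls $B_{s'}(z')$ removed. For the top component we use $\T$ in place of $B_s(z)$, and omit below everything that concerns the outer boundary, including the rescaling. The sets $\Omega$ are disjoint. At a point outside their union, $\rho$ lies within a factor two of a gap between components, so $\si\ge H-1$. By (a), (C1) and \eqref{fubini}, the energy of $u$ on the set of these points is $O(\eta^2)$.

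Extend $u|_\Omega$ across each boundary sphere by $\Pi(p+\chi(u-p))$, with $p$ from \eqref{cutsmall} and a cut-off function $\chi$ at the corresponding scale. We obtain a mapping $\tilde u$ which is constant outside $B_{2s}(z)$ and on each $B_{s'/2}(z')$. Thus $E(u)=\sum E(\tilde u)+O(\eta^2)$.

Rescale by the factor $1/(10s)$ about $z$, and regard $\tilde u$ as a mapping on $\T$. We describe its configuration before rescaling. The points are those of the cluster of $z$ (all points for the top component), and the radii are $\max(r_i,s')$. The new set of scales consists of $S\cap[s',s]$, of $s'$, and of the numbers required by the definition. After rescaling, the radii are at least $e^{-2LH}/10\ge\eta^K$. We have $\tilde\rho\approx\max(\rho,s')$ on $B_{4s}(z)$. Also $\tilde\si\le\si+C$ on $\Omega$, and $\tilde\si\lesssim1$ near the boundary spheres. Hence (a) and (b) for $\tilde u$ follow from the same properties of $u$ and from \eqref{cutsmall}.

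For (c), let $\|X\|_{\tilde\rho}\le1$. After subtracting a constant, $X(z)=0$. Put
\[
X'=\chi\Big(X+\sum_{z'}\chi_{z'}\big(X(z')-X\big)\Big).
\]
Here $\chi$ equals one on $B_{s/4}(z)$ and is supported in $B_{s/2}(z)$, while $\chi_{z'}$ equals one on $B_{2s'}(z')$ and is supported in $B_{4s'}(z')$. Then $\|X'\|_\rho\lesssim1$, and $DX'$ is supported in $\Omega$. Hence $I(\tilde u;X')=I(u;X')=O(\eta)$. On the support of $D(X-X')$, the mapping $\tilde u$ is either locally constant or controlled by \eqref{cutsmall}. Hence $I(\tilde u;X-X')=O(\eta^2)$.
\end{proof}

\subsection{A linear estimate}

From now on in this section, all radii are at least $\eta^K$. Then $\si\lesssim\ell$ and $\mu(\T)\lesssim\ell$. We write $A\lp B$ if $A\le C\ell^CB$, with $C$ independent of $\eta$ and of the configuration.

Given a configuration, let $\cX$ and $\cY$ be the spaces $W^{4,2}(\T,\R^m)$ and $L^2(\T,\R^m)$ with the Hilbert norms
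\[
\|\phi\|_\cX^2=\sum_{l=0}^4\int\rho^{2l}|D^l\phi|^2d\mu,\qquad\|f\|_\cY^2=\int\rho^8|f|^2d\mu.
\]
Consider linear operators $R\colon\cX\to\cY$ with
\begin{equation}\label{Rbound}
|R\phi|_x^*\le C_1e^{-c\si(x)}\sum_{l=0}^3\rho(x)^{l-2}\|D^l\phi\|_{L^2(\mathsf B_x)}.
\end{equation}
If $|v|_x\lesssim e^{-c\si(x)}$, then the linearization $R=Q_{g_0}'(v)$ satisfies \eqref{Rbound}. Indeed, by \eqref{terms} each of its terms contains a derivative of $v$ and at most three derivatives of $\phi$. On a rescaled cell, the products are estimated by $W^{3,2}\subset L^\infty$ and $W^{1,2}\subset L^4$.

\begin{lemma}\label{lem:linear}
For every configuration of size $L$ there is a finite set $Z\subset\T$, of cardinality bounded in terms of $L$, $c$ and $C_1$, such that $\pi\phi=(\phi(z))_{z\in Z}$ satisfies
\[
\|\phi\|_\cX\lp\|\De^2\phi-R\phi\|_\cY+|\pi\phi|
\]
for all $\phi\in\cX$ and all $R$ obeying \eqref{Rbound}.
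\end{lemma}

\begin{proof}
Let $a=\sup_x|\phi|_x$. The Green function $\Gamma$ of $\De^2$ on $\T$ satisfies $|D\Gamma(x)|\lesssim1/|x|$. Hence the integral of $|D\phi|$ over the doubled cell at $x$ is at most $C\rho(x)^3\|\De^2\phi\|_1$. By Poincar\'e's inequality and interior estimates,
\begin{equation}\label{green}
a\lesssim\|\De^2\phi\|_1+\sup_x|\De^2\phi|_x^*.
\end{equation}

Let $K_1\ge3$ and $\nu,\nu'>0$. By (C1), there is a set $Z$ with at most $C(L,K_1,\nu')$ points such that every $y$ with $\si(y)\le K_1+1$ lies within $\nu'\rho(y)$ of $Z$. Since $\rho|D\phi|\lesssim a$, this and (C3) give
\[
|\phi|\lesssim\nu'a+|\pi\phi|\quad\text{on }\{\si\le K_1+1\},\qquad|\phi|\lesssim(1+\si)a+|\pi\phi|\quad\text{on }\T.
\]
By interpolation, the sum in \eqref{Rbound} is at most $\nu a+C_\nu\sup_{\mathsf B_x}|\phi|$. Therefore
\[
|R\phi|_x^*\lesssim e^{-c\si(x)}\cdot\begin{cases}(\nu+C_\nu\nu')a+C_\nu|\pi\phi|&\text{if }\si(x)\le K_1,\\ (1+\si(x))a+|\pi\phi|&\text{if }\si(x)>K_1.\end{cases}
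\]
Given $\theta>0$, choose $K_1$ large, then $\nu$ small, and then $\nu'$ small. We obtain
\[
|R\phi|_x^*\le e^{-c\si(x)/2}\big(\theta a+C_\theta|\pi\phi|\big).
\]
Since $\int e^{-c\si/2}d\mu\lesssim1$, it follows from \eqref{fubini} and \eqref{green} that
\[
a\lesssim\ell^{1/2}\|\De^2\phi-R\phi\|_\cY+\theta a+C_\theta|\pi\phi|.
\]
We fix $\theta$ small, independently of $\eta$, and absorb $\theta a$. Finally, $\|\phi\|_\infty\lesssim\ell a+|\pi\phi|$ and $\|\phi\|_\cX\lesssim\ell^{1/2}(a+\|\phi\|_\infty)$.
\end{proof}

\subsection{The finite dimensional reduction}

\begin{proof}[Proof of Proposition \ref{prop:sard}]
If two sets are covered by $n_1$ and $n_2$ intervals of length $\eta$, then their sum is covered by $2n_1n_2$ such intervals. Since $\ep$ is arbitrary, Lemma \ref{lem:cut} reduces the problem, after renaming the constants, to those $u\in\cC_{L,c}(\eta)$ whose radii are at least $\eta^K$. After a translation, $x_1=0$. Fix $\ep'\in(0,1)$ and put $\beta=\eta^{\ep'}$. Note that $\beta^{1/2}\ell^C\to0$ as $\eta\to0$, for every fixed $C$.

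\smallskip
\emph{1. Types of configurations.} The \emph{type} of a configuration records the following data:
\begin{itemize}
\item the number of points, and the integer parts of $\log_2s$ for $s\in S$;
\item for each $(i,j)$, the integer part $a_{ij}$ of $\log_2(r_i+|x_i-x_j|)$;
\item for each $(i,j)$, the cube containing $x_i-x_j$ in a fixed partition of $\T$ into cubes of diameter between $\beta2^{a_{ij}-1}$ and $\beta2^{a_{ij}}$.
\end{itemize}
The number of types is $\lp\beta^{-4L^2}$. Fix a type and a reference configuration of that type; $\rho$, $\si$, $\cX$ and $\cY$ now refer to it. Any configuration of the same type has points $x_i+y_i$, where $y_i\in\R^4$, $y_1=0$ and
\[
|y|_*:=\max_{i,j}\frac{|y_i-y_j|}{r_i+|x_i-x_j|}\le\beta.
\]
On the space of all $y$ with $y_1=0$, we use linear coordinates in which $|\cdot|_*$ is equivalent to the Euclidean norm, with constants depending only on the dimension.

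\smallskip
\emph{2. Moving the points.} Let $\rho_i(x)=r_i+|x-x_i|$, and define
\[
w_i(x)=\Big(r_i^2+\sum_{a=1}^4\sin^2\big(\pi(x-x_i)_a\big)\Big)^{-1},\qquad\varphi_i=\frac{w_i}{\sum_jw_j},\qquad X_y=\sum_i\varphi_iy_i.
\]
Then $w_i\approx\rho_i^{-2}$ and $|D^l\varphi_i|\lesssim\rho^{2-l}\rho_i^{-2}$ for $l\ge0$. If $\rho(x)=\rho_j(x)$, then $|y_i-y_j|\le2|y|_*\rho_i(x)$. Writing $X_y-y_j=\sum_i\varphi_i(y_i-y_j)$, we find
\begin{equation}\label{Xy}
|X_y-y_i|\lesssim|y|_*\rho_i\quad\text{for all }i,\qquad|D^lX_y|\lesssim|y|_*\rho^{1-l}\quad\text{for }l\ge1.
\end{equation}
For small $|y|_*$, the mapping $\psi_y={\rm id}+X_y$ is a diffeomorphism of $\T$. Put $g_y=\psi_y^*g_0$ and, for $v\in\cX$,
\[
\cF(v,y)=\De_{g_y}^2v-Q_{g_y}(v)\in\cY,\qquad\cE(v,y)=E_{g_y}(\Pi\circ v).
\]
By \eqref{Xy}, on every rescaled cell the metric $g_y$ is bounded, together with each of its derivatives in $x$ and $y$. The $W^{4,2}$ norm of $v$ on such a cell is at most $C\|v\|_\cX$, and $\mu(\T)\lesssim\ell$. In view of \eqref{terms}, $\cF$ and $\cE$ are therefore smooth, and each of their derivatives is $\lp1$ wherever $\|v\|_\cX\lp1$.

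Let $u$ have a configuration of our type, with parameter $y$ and functions $\rho',\si'$. Set $v=u\circ\psi_y$, and call $(v,y)$ an \emph{admissible pair}. By \eqref{Xy}, $\rho'\circ\psi_y\approx\rho$, and hence $\si'\circ\psi_y=\si+O(1)$. So (a) gives $|v|_x\lesssim e^{-c\si(x)}$ and $\|v\|_\cX\lp1$. Moreover, $\cE(v,y)=E(u)$ and $\cF(v,y)=\tau(u)\circ\psi_y$, and
\[
\partial_v\cE(v,y)\phi=2\int\cF(v,y)\cdot\phi\,dv_{g_y},\qquad\partial_y\cE(v,y)y'=-I(u;X_{y'}\circ\psi_y^{-1}).
\]
The last identity holds because $\cE(v,y+sy')=E\big(u\circ({\rm id}+sX_{y'}\circ\psi_y^{-1})^{-1}\big)$. Thus (b), (c) and \eqref{Xy} imply
\begin{equation}\label{almost}
\|\cF(v,y)\|_\cY+\|D\cE(v,y)\|\lp\eta.
\end{equation}

\smallskip
\emph{3. Reduction to finitely many variables.} Let $\pi$ be given by Lemma \ref{lem:linear}. Its target has bounded dimension, and $\pi v$ is bounded for admissible pairs. Group the admissible pairs according to the cube of side $\beta$ which contains $\pi v$. Over all types, the number of groups is $\lp\beta^{-C_2}$, where $C_2$ does not depend on $\ep'$.

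Fix a group and a member $(v_0,y_0)$. For any other member $(v,y)$,
\[
(\De^2-R)(v-v_0)=\cF(v,0)-\cF(v_0,0),\qquad R=\int_0^1Q_{g_0}'\big(v_0+s(v-v_0)\big)\,ds.
\]
By \eqref{almost} and $|y|_*,|y_0|_*\le\beta$, the right-hand side of the first equation is $\lp\beta$ in $\cY$. Lemma \ref{lem:linear} gives $\|v-v_0\|_\cX\lp\beta$.

The same lemma shows that $\phi\mapsto(\partial_v\cF(v_0,0)\phi,\pi\phi)$ is bounded below. Since the spaces are Hilbert spaces, this operator has a left inverse $\mathcal B$ with $\|\mathcal B\|\lp1$. For $\zeta=(\xi,y)$ in the Euclidean ball of radius $C\beta$ about $(\pi v_0,0)$, put
\[
\Theta(v,\zeta)=\mathcal B\big(\cF(v,y),\pi v-\xi\big).
\]
Then $\|\Theta(v_0,\zeta)\|_\cX\lp\beta$, and $\|\partial_v\Theta-{\rm Id}\|\lp\beta^{1/2}$ on the ball $\|v-v_0\|_\cX\le\beta^{1/2}$. For small $\eta$, the contraction principle gives a unique solution $V(\zeta)$ of $\Theta(V(\zeta),\zeta)=0$ in this ball. It is smooth in $\zeta$, and differentiating the equation shows that each derivative of $V$ is $\lp1$. Consequently, the function
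\[
f(\zeta)=\cE(V(\zeta),y)
\]
satisfies $\|f\|_{C^r}\lp1$ for every fixed $r$. The number of its variables is at most a constant $d$, which does not depend on $\ep'$ or $r$.

\smallskip
\emph{4. Conclusion.} Let $(v,y)$ be a member of the group, coming from $u$, and take $\zeta=(\pi v,y)$. By \eqref{almost}, $\|\Theta(v,\zeta)\|_\cX\lp\eta$, so $\|v-V(\zeta)\|_\cX\lp\eta$. Using \eqref{almost} again, we obtain
\[
|E(u)-f(\zeta)|+|Df(\zeta)|\lp\eta.
\]
Divide $f$ by a suitable $C\ell^C$, rescale its domain to the unit ball, and apply Proposition \ref{prop:yomdin}. The energies in one group are then covered by $\lp\eta^{-d/r}$ intervals of length $\eta$. For all groups together we need $\lp\eta^{-C_2\ep'-d/r}$ intervals. It remains to choose $\ep'$ small and $r$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sard}]
Let $E(u)\le\La$ and $\|\tau(u)\|_2\le\de$. Lemma \ref{lem:config} gives (a), and (b) holds with $\eta=4\de$. For (c), subtract a constant from $X$ so that $\|X\|_\infty\lesssim\|X\|_\rho$, and use the first line of \eqref{inner}. Thus $u\in\cC_{L,c}(C\de)$, and Proposition \ref{prop:sard} applies.
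\end{proof}

\section{Uniform Besov estimates}\label{sec:besov}

\subsection{Concentrated mappings}

The next lemma is the only place where homogeneity is used.

\begin{lemma}\label{lem:gauge}
Given $\La$, there exist $L$, $c$ and $C$ such that the following holds for small $\de$. Let $g$ be a metric on $\T$, $U\in W^{4,2}(\T,N)$ and $p\in N$, with
\[
\|g-g_0\|_{C^4}\le\La\de^2,\qquad E_g(U)\le\La,\qquad\|\tau_g(U)\|_2+\|U-p\|_2\le\La\de.
\]
Then there is $U'\in\cC_{L,c}(C\de^\gamma)$ with $|E(U')-E_g(U)|\le C\de^\gamma$.
\end{lemma}

\begin{proof}
Take the configuration of Lemma \ref{lem:config}, so that $U$ satisfies (a). Put $f=\tau_g(U)$ and $\vartheta=\min(1,\de\rho^{-2})$. By \eqref{loc}, rescaled to a cell,
\begin{equation}\label{theta}
|U|_x+\sup_{\mathsf B_x}|U-p|\lesssim\vartheta(x).
\end{equation}
Summing over the dyadic values of $\rho$ with the help of (C1), we also have
\begin{equation}\label{rhotheta}
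\rho\vartheta\le\de^{1/2},\qquad\int\rho\vartheta\,d\mu\lesssim\de^{1/2},\qquad\int\rho^2d\mu\lesssim1.
\end{equation}

Let $\|X\|_\rho\le1$. After subtracting a constant, which does not change $I$, we may assume $|X|\lesssim1$. Since $\int|U|_x^2d\mu\lesssim1$, passing from $g$ to $g_0$ changes each of $E_g(U)$ and $I_g(U;X)$ by $O(\de^2)$. Also $|\tau(U)-f|_x^*\lesssim\de^2$. Furthermore, $\|DU\|_2^2\le\|U-p\|_2\|\De U\|_2\lesssim\de$, and so
\begin{equation}\label{IU}
|I(U;X)|\lesssim\|f\|_2\|DU\|_2+\de^2\lesssim\de^{3/2}.
\end{equation}
As $|f|^*_x\lesssim\de$, this proves the lemma for $\gamma=1$, with $U'=U$.

Now let $N$ be homogeneous, and let $\mathfrak g\subset\mathfrak{so}(m)$ be the Lie algebra of the transitive group. For $A\in\mathfrak g$, the field $AU$ is tangent to $N$, so
\[
\int f\cdot AU\,dv_g=\int\De_gU\cdot A\De_gU\,dv_g=0.
\]
It follows that $|\int f\cdot Ap\,dx|\lesssim|A|\de^2$. The linear mapping $A\mapsto Ap$ from $\mathfrak g$ onto $T_pN$ has a right inverse whose norm is independent of $p$. Hence $\bar f=\int\Pi'(p)f\,dx$ is $O(\de^2)$, and there is $W\in W^{4,2}(\T,\mathfrak g)$ with
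\[
(\De^2W)p=\Pi'(p)f-\bar f,\qquad\|W\|_{W^{4,2}}\lesssim\de.
\]
In particular $\|DW\|_\infty+\|D^2W\|_4\lesssim\de$, and so $|W|_x\lesssim\de\rho(x)$.

Set $U'=e^{-W}U$. This mapping takes values in $N$. It satisfies (a), because $|U'|_x\lesssim|U|_x+\de\rho$ and $\rho\le4e^{-\si}$. For (b), we use $\Pi'(U')=e^{-W}\Pi'(U)e^W$, Leibniz's rule, and $\|e^W\De^2e^{-W}+\De^2W\|_2\lesssim\de^2$. They give
\[
\big|e^W\tau(U')-\tau(U)+(\De^2W)U\big|_x^*\lesssim|W|_x|U|_x+\de^2\lesssim\de\rho\vartheta+\de^2.
\]
On the other hand, $f=\Pi'(U)f$, so
\[
f-(\De^2W)U=\big(\Pi'(U)-\Pi'(p)\big)f+\bar f-(\De^2W)(U-p).
\]
By \eqref{theta}, the norm $|\cdot|_x^*$ of this expression is at most $C(\de\rho^2\vartheta+\de^2)$. With \eqref{rhotheta} we conclude that $|\tau(U')|_x^*\lesssim\de^{3/2}$.

Finally, for $l=1,2$,
\[
\rho(x)^{l-2}\|e^WD^lU'-D^lU\|_{L^2(\mathsf B_x)}\lesssim\de\rho(x).
\]
The integrands of $E$ and $I$ do not change when the first and second derivatives of the mapping are rotated pointwise in $\R^m$. Therefore
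\[
|E(U')-E(U)|+|I(U';X)-I(U;X)|\lesssim\int\de\rho(\vartheta+\de\rho)\,d\mu\lesssim\de^{3/2}.
\]
Together with \eqref{IU}, this proves (c) and the assertion on the energy.
\end{proof}

\subsection{The energy at high frequencies}

\begin{proposition}\label{prop:high}
Let $\La,\ep>0$. For each small $\de>0$ there is a union $\Sigma_\de$ of at most $C\de^{-\ep}$ intervals of length $\de^\gamma$ with the following property. Suppose that $2^{-k}\le\de$, that $u\in W^{4,2}(M,N)$ has $E(u)\le\La$, and that, on $M_k$,
\begin{equation}\label{hyp}
\|\tau(u)\|_2+\sup_{x}\inf_{p\in\R^m}\|u-p\|_{L^2(B_1(x))}\le\La\de.
\end{equation}
Then $\|\De P_{>k}u\|_2^2\in\Sigma_\de$.
\end{proposition}

It is essential that $\Sigma_\de$ does not depend on $k$.

\begin{proof}
We work on $M_k$. In normal coordinates on balls of bounded radius, the metric is within $C\de^2$ of $g_0$ in $C^4$.

\smallskip
\emph{1. Isolating the concentration.} Let
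\[
\mathcal Z=\{x:\|\na u\|_{L^4(B_2(x))}>\ep_0/2\}.
\]
By \eqref{glob}, $\mathcal Z$ is covered by a bounded number of balls $B_R(z_i)$ with $R=10$. Whenever two of the balls $B_{10R}(z_i)$ meet, discard one of the two centres and replace $R$ by $21R$. We end with $R\lesssim1$ and disjoint balls $B_{10R}(z_i)$ such that the $B_R(z_i)$ cover $\mathcal Z$.

By \eqref{hyp} and a chain of overlapping unit balls, there are $p_i\in N$ with $\|u-p_i\|_{L^2(B_{10R}(z_i))}\lesssim\de$. By \eqref{loc},
\begin{equation}\label{annulus}
\|u-p_i\|_{W^{4,2}(B_{8R}(z_i)\setminus B_{2R}(z_i))}\lesssim\de.
\end{equation}
Let $\chi_i$ equal one on $B_{3R}(z_i)$ and be supported in $B_{4R}(z_i)$. Put
\[
h_i=\chi_i(u-p_i),\qquad h=\sum_ih_i,\qquad v=u-h.
\]
Clearly $\|h\|_2\lesssim\de$.

\smallskip
\emph{2. The regular part.} We claim that $\|\De^2v\|_2\lesssim\de$. On $B_{3R}(z_i)$ the function $v$ is constant, and on the surrounding annuli we have \eqref{annulus}. So it suffices to estimate $Q_g(u)$ outside the balls $B_{2R}(z_i)$. Put
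\[
\kappa(x)=\|\na^2u\|_{L^2(B_2(x))}+\|\na u\|_{L^4(B_2(x))}^2+\|\tau(u)\|_{L^2(B_2(x))},
\]
so that $\int\kappa^2\lesssim1$. Let $x\notin\mathcal Z$. By Lemma \ref{lem:local} and Poincar\'e's inequality, $\|Q_g(u)\|_{L^2(B_1(x))}\lesssim\kappa(x)$. The interior estimate for $\De(\De u)=\tau(u)+Q_g(u)$ then gives
\[
\|\na\De u\|_{L^2(B_{1/2}(x))}\lesssim\kappa(x).
\]
By \eqref{loc} and \eqref{hyp}, we also have $\|\na u\|_{W^{3,2}(B_1(x))}\lesssim\de$. Hence, on $B_1(x)$,
\[
\|\na u\|_\infty\lesssim\de,\qquad\|\na^2u\|_4^2\lesssim\|\na^2u\|_2\|\na^2u\|_{W^{2,2}}\lesssim\de\kappa(x).
\]
Inserting these bounds and $|\Ric|\lesssim\de^2$ into \eqref{Qcov}, we obtain $\|Q_g(u)\|_{L^2(B_{1/2}(x))}\lesssim\de\kappa(x)$. The claim follows by squaring and integrating over $x\notin\mathcal Z$.

Since $\|\De P_{>k}v\|_2\le\|\De^2v\|_2$ and $\|\De P_{\le k}h\|_2\le\|h\|_2$, we deduce
\begin{align*}
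\|\De P_{>k}u\|_2^2&=\|\De P_{>k}h\|_2^2+2\langle\De^2v,P_{>k}h\rangle+\|\De P_{>k}v\|_2^2\\
&=\sum_i\|\De h_i\|_2^2+O(\de^2).
\end{align*}

\smallskip
\emph{3. The concentrated part.} The mapping $U_i=\Pi(p_i+h_i)$ equals $u$ on $B_{3R}(z_i)$ and $p_i$ outside $B_{4R}(z_i)$. By \eqref{annulus},
\[
E(U_i)=\|\De h_i\|_2^2+O(\de^2),\qquad\|\tau(U_i)\|_2+\|U_i-p_i\|_2\lesssim\de.
\]
In normal coordinates at $z_i$, interpolate the metric to $g_0$ on $B_{6R}\setminus B_{5R}$ and rescale by the factor $1/(20R)$. Then $U_i$ becomes a mapping on $\T$ to which Lemma \ref{lem:gauge} applies. Thus, up to $O(\de^\gamma)$, the number $\|\De P_{>k}u\|_2^2$ is a sum of boundedly many elements of $E(\cC_{L,c}(C\de^\gamma))$. Proposition \ref{prop:sard}, with a smaller $\ep$, completes the proof.
\end{proof}

\subsection{Counting the frequencies}

\begin{proof}[Proof of Theorem \ref{thm:besov}]
Fix $t\ge t_*$ and put $w=u(t)$. Choose $k_0\ge0$ with $16^{-k_0}<t_*$. For $k\ge k_0$, set
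\[
\mathcal I_k=[t-16^{-k},t-16^{-k-1}],\qquad d_k^2=\int_{\mathcal I_k}\|\partial_tu\|_2^2,
\]
and set $d_k=0$ for $k<k_0$. Put
\[
a_k=\|\De P_kw\|_2,\qquad b_k=(a_k^2+d_k^2+4^{-k})^{1/2}.
\]
By \eqref{energy}, $\sum_kb_k^2\lesssim1$. For $k\ge k_0$, choose $s_k\in\mathcal I_k$, in the set of full measure from the definition of a solution, such that $u_k=u(s_k)$ satisfies $\|\tau(u_k)\|_{L^2(M)}\lesssim4^kd_k$. Define
\[
\Psi_k=E(u_k)-\|\De P_{\le k}w\|_2^2.
\]
By \eqref{energy}, this sequence is nonincreasing, and
\begin{equation}\label{drop}
\Psi_{k'}-\Psi_{k''}\ge a_k^2+d_k^2\qquad\text{for }k_0\le k'<k<k''.
\end{equation}

\smallskip
\emph{1. Peaks.} Call $k$ a \emph{peak} if $b_j\le2^{|j-k|/2}b_k$ for all $j$. Given $j$, let $k$ maximize $2^{-|j-k|/2}b_k$. Then $k$ is a peak by the triangle inequality, and $b_j\le2^{-|j-k|/2}b_k$. Hence
\begin{equation}\label{peaks}
[w]_q^q\le\sum_jb_j^q\lesssim\sum_{k\text{ peak}}b_k^q.
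\end{equation}

\smallskip
\emph{2. The value of $\Psi$ at a peak.} Let $\de$ be small, and let $k\ge k_0$ be a peak with $\de/2<b_k\le\de$. Then $2^{-k}\le\de$. On $M_k$, the Cauchy--Schwarz inequality in time and \eqref{bern} give
\begin{align*}
\|\tau(u_k)\|_2+\|u_k-w\|_2+\|P_{>k}w\|_2&\lesssim\sum_{j\ge k}4^{k-j}b_j\lesssim\de,\\
\|\na P_{\le k}w\|_\infty+\|\De^2P_{\le k}w\|_2&\lesssim\sum_{j\le k}2^{j-k}b_j\lesssim\de.
\end{align*}
So $u_k$ satisfies \eqref{hyp}, with a larger constant in place of $\La$. Moreover,
\begin{align*}
\|\De P_{\le k}u_k\|_2^2-\|\De P_{\le k}w\|_2^2&=2\langle\De^2P_{\le k}w,u_k-w\rangle+\|\De P_{\le k}(u_k-w)\|_2^2\\
&=O(\de^2).
\end{align*}
Thus $\Psi_k=\|\De P_{>k}u_k\|_2^2+O(\de^2)$. By Proposition \ref{prop:high}, all these values $\Psi_k$ lie in a union of $C\de^{-\ep}$ intervals of length $C\de^\gamma$.

\smallskip
\emph{3. The number of peaks.} All but at most two of the peaks in Step 2 satisfy $4^{-k}\le\de^2/8$, and hence $a_k^2+d_k^2\ge\de^2/8$. By \eqref{drop}, one interval of length $C\de^\gamma$ contains $\Psi_k$ for at most $C\de^{\gamma-2}$ of them. Therefore
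\[
\#\{k\text{ peak}:\de/2<b_k\le\de\}\lesssim\de^{\gamma-2-\ep}.
\]
Since $\sum_kb_k^2\lesssim1$, the peaks for which $b_k$ is not small contribute a bounded amount to \eqref{peaks}. Summing over dyadic $\de$, we obtain
\[
[w]_q^q\lesssim1+\sum_{i\ge0}2^{-i(q+\gamma-2-\ep)}.
\]
This is finite if we choose $\ep<q+\gamma-2$.
\end{proof}

\section{Bubble decomposition and the continuity result}\label{sec:bubbles}

We first record some properties of a bubble $\om$. Apply Lemma \ref{lem:neck} to $\om(2^i\,\cdot)$ and let $i\to\infty$. This gives $e_j(\om)\le C_\om2^{-cj}$ for $j\ge0$. Hence $\om(\infty)$ exists, and a dyadic partition of unity yields
\begin{equation}\label{pieces}
\om-\om(\infty)=\sum_{i\ge0}f_i,\qquad\|f_i(2^i\,\cdot)\|_{W^{4,2}}\le C_\om2^{-ci},
\end{equation}
where $f_0$ is supported in $B_2$ and $f_i$ in $B_{2^{i+1}}\setminus B_{2^{i-1}}$ for $i\ge1$.

Let $\tilde f_i$ be the corresponding piece of $\om[x,\la]$, and put $s=2^i\la$, where $\la\le1$. This piece vanishes unless $s\lesssim1$, and
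\[
s^{-2}\|\tilde f_i\|_2+s^2\|\De^2\tilde f_i\|_2+\|\De^2\tilde f_i\|_1\le C_\om2^{-ci}.
\]
So $\|\De P_k\tilde f_i\|_2\le C_\om2^{-ci}\min(4^ks^2,4^{-k}s^{-2})$. Consequently, for every $q>0$,
\begin{equation}\label{bubbleq}
[\tilde f_i]_q\le C_{\om,q}2^{-ci},\qquad\big[\om[x,\la]\big]_q\le C_{\om,q},
\end{equation}
uniformly in $x$ and $\la\le1$.

The energies of bubbles have a positive lower bound. Indeed, the decay justifies \eqref{glob} for $\om$ on $\R^4$. If $E(\om)$ were small, Lemma \ref{lem:local} would apply to $\om(R\,\cdot)$ for every $R$. It would give $|D\om|\lesssim1/R$ on $B_R$, so $\om$ would be constant.

\begin{proof}[Proof of Theorem \ref{thm:bubbles}]
Put $w_n=u(t_n)$. We pass to subsequences freely, so that $w_n\rightharpoonup u_*$ in $W^{2,2}$. If $T<\infty$, then $u_*=u(T)$ by continuity in $L^2$.

\smallskip
\emph{1. Rescaled limits are biharmonic.} Let $\la_n\to0$ be arbitrary. Since $\|\partial_tu\|_2^2$ is integrable in time, its integral over $[t_n-\la_n^4,t_n]$ tends to zero. Choosing a good time in this interval, we find $u_n\in W^{4,2}(M,N)$ with $E(u_n)\le\La$ and
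\begin{equation}\label{approx}
\la_n^2\|\tau(u_n)\|_2+\la_n^{-2}\|u_n-w_n\|_2\to0.
\end{equation}
If $T=\infty$, the same holds with $\la_n=1$.

Let $x_n\in M$, and let $\om$ be a weak $W^{2,2}_{\rm loc}$ limit of $w_n(\exp_{x_n}(\la_n\,\cdot))$. Then $D^2\om\in L^2$ and $D\om\in L^4$. By \eqref{approx}, $\om$ is also the limit of the rescaled $u_n$, whose bitension fields tend to zero in $L^2$. By Lemma \ref{lem:local}, these mappings are locally bounded in $W^{4,2}$ away from finitely many points. Hence
\[
\int\De\om\cdot\De\big(\Pi'(\om)\phi\big)=0
\]
for all test functions $\phi$ which vanish near those points. Logarithmic cut-off functions, which are bounded and tend to zero in $W^{2,2}$, remove this restriction. Thus $\om$ is weakly biharmonic. Weakly biharmonic $W^{2,2}$ mappings on domains of $\R^4$ are smooth \cite{W04,LR}, so $\om$ is constant or a bubble. If $T=\infty$, the same argument with $\la_n=1$ shows that $u_*$ is weakly biharmonic.

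\smallskip
\emph{2. Extraction of the bubbles.} Put
\[
\mathfrak m(r)=\sup_{x\in M,\ \la>0}\la^{-1}\|\na r\|_{L^2(B_\la(x))},\qquad r_n^0=w_n-u_*.
\]
Suppose that $J$ bubbles have been found, with parameters satisfying \eqref{orth}. Suppose also that the remainder $r_n^J$ tends weakly to zero, and that so does its gradient after rescaling by $(x_n^j,\la_n^j)$, for each $j\le J$.

If $\mathfrak m(r_n^J)\not\to0$, choose $(x_n,\la_n)$ such that $\la_n^{-1}\|\na r_n^J\|_{L^2(B_{\la_n}(x_n))}$ is bounded below. By Rellich's theorem, $\la_n\to0$, and the rescaled gradients of $r_n^J$ have a nonzero limit. Hence the new parameters satisfy \eqref{orth} with respect to the old ones. Under the new rescaling, the gradients of $u_*$ and of the old bubbles tend weakly to zero. This is clear for smooth functions and compactly supported profiles, and follows in general by approximation, using \eqref{bubbleq}. By Step 1, the nonzero limit is therefore the gradient of a bubble $\om_{J+1}$.

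The new remainder $r_n^{J+1}=r_n^J-\om_{J+1}[x_n,\la_n]$ satisfies the induction hypotheses, and
\[
\|\De r_n^{J+1}\|_2^2=\|\De r_n^J\|_2^2-E(\om_{J+1})+o(1).
\]
By the lower bound on bubble energies, the process stops. The final remainder satisfies $\mathfrak m(r_n)\to0$ and
\begin{equation}\label{pyth}
E(w_n)=E(u_*)+\sum_{j=1}^JE(\om_j)+\|\De r_n\|_2^2+o(1).
\end{equation}

\smallskip
\emph{3. The remainder at one frequency.} We claim that $\|\De P_{k_n}r_n\|_2\to0$ for every sequence $k_n$. For bounded $k_n$ this follows from weak convergence. So let $\la_n=2^{-k_n}\to0$, and put
\[
\phi_n=\big(e^{\la_n^2\De}-e^{4\la_n^2\De}\big)r_n.
\]
The function $e^{-s}-e^{-4s}$ is nonnegative for $s\ge0$, bounded below on $[\frac14,1]$, and at most $C\min(s,1/s)$. Hence
\[
\|\De P_{k_n}r_n\|_2^2\lesssim\langle\De r_n,\De\phi_n\rangle,\qquad\la_n^{-2}\|\phi_n\|_2+\|\De\phi_n\|_2+\la_n^2\|\De^2\phi_n\|_2\lesssim1.
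\]
The kernel which defines $\phi_n$ has integral zero and a Gaussian bound at scale $\la_n$. By Poincar\'e's inequality, the average over $B_{2^i\la_n}(x)$ of the deviation of $r_n$ from its mean on $B_{\la_n}(x)$ is at most $C(1+i)\mathfrak m(r_n)$. Therefore $\|\phi_n\|_\infty\lesssim\mathfrak m(r_n)\to0$. By \eqref{glob}, also $\|\na\phi_n\|_4\to0$.

Take $u_n$ as in \eqref{approx}. Then
\begin{align*}
\langle\De w_n,\De\phi_n\rangle&=\langle w_n-u_n,\De^2\phi_n\rangle+\langle\tau(u_n),\phi_n\rangle+\langle Q_g(u_n),\phi_n\rangle\\
&=\langle Q_g(u_n),\phi_n\rangle+o(1).
\end{align*}
Integrating by parts once in the first term of \eqref{Qcov}, we obtain
\[
|\langle Q_g(u_n),\phi_n\rangle|\lesssim\|\phi_n\|_\infty+\|\na\phi_n\|_4\to0.
\]
Next, $u_*$ can be approximated in $W^{2,2}$ by smooth functions. By \eqref{bubbleq}, each $\om_j[x_n^j,\la_n^j]$ can be approximated in the norm $[\,\cdot\,]_2$, uniformly in $n$, by a finite sum of the pieces from \eqref{pieces}. The bilaplacians of these approximations are bounded in $L^1$, and $\|\phi_n\|_\infty\to0$. So $u_*$ and the bubbles also contribute $o(1)$ to $\langle\De r_n,\De\phi_n\rangle$. This proves the claim.

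\smallskip
\emph{4. Summation over the frequencies.} Let $2-\gamma<q'<q$. By Theorem \ref{thm:besov}, $[w_n]_{q'}$ is bounded, and $[u_*]_{q'}<\infty$ by Fatou's lemma. With \eqref{bubbleq}, this shows that $[r_n]_{q'}$ is bounded. By Step 3,
\[
[r_n]_q^q\le[r_n]_{q'}^{q'}\,\sup_k\|\De P_kr_n\|_2^{q-q'}\to0.
\]
Since $r_n\to0$ in $L^2$, the case $q=2$ gives \eqref{rem}. The energy identity now follows from \eqref{pyth}.

Finally, let $T<\infty$. After rescaling by $(x_n^j,\la_n^j)$, the gradient of $w_n-u(T)$ has a nonzero limit. Hence
\[
(\la_n^j)^2\le C\|w_n-u(T)\|_2\le C|T-t_n|^{1/2}\Big|\int_{t_n}^T\|\partial_tu\|_2^2\Big|^{1/2},
\]
with $C$ independent of $n$. Thus $\la_n^j=o(|T-t_n|^{1/4})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cont}]
For homogeneous $N$ we have $2-\gamma=\frac12$, so we may take $q=1$. Theorem \ref{thm:besov} and Fatou's lemma give $[u(T)]_1<\infty$, and $u(T)$ is continuous by \eqref{bern}. By Theorem \ref{thm:bubbles}, $[r_n]_1\to0$ and $r_n\to0$ in $L^2$. Using \eqref{bern} once more, we conclude that $r_n\to0$ uniformly.
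\end{proof}

\begin{thebibliography}{99}

\bibitem{BL} C. Breiner and T. Lamm, \emph{Compactness results for sequences of approximate biharmonic maps}, Pacific J. Math. 276 (2015), 59--92.

\bibitem{CZ} Y. Chen and M. Zhu, \emph{Quantization for biharmonic maps from non-collapsed degenerating Einstein 4-manifolds}, arXiv:2104.08830.

\bibitem{DT} W. Ding and G. Tian, \emph{Energy identity for a class of approximate harmonic maps from surfaces}, Comm. Anal. Geom. 3 (1995), 543--554.

\bibitem{Ga} A. Gastel, \emph{The extrinsic polyharmonic map heat flow in the critical dimension}, Adv. Geom. 6 (2006), 501--521.

\bibitem{Ge} P. G\'erard, \emph{Description du d\'efaut de compacit\'e de l'injection de Sobolev}, ESAIM Control Optim. Calc. Var. 3 (1998), 213--233.

\bibitem{GXZ} C.-Y. Guo, C.-L. Xiang and G.-F. Zheng, \emph{The Lamm--Rivi\`ere system I: $L^p$ regularity theory}, Calc. Var. Partial Differential Equations 60 (2021), Paper No. 213.

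\bibitem{He} F. H\'elein, \emph{Regularity of weakly harmonic maps from a surface into a manifold with symmetries}, Manuscripta Math. 70 (1991), 203--218.

\bibitem{HM} P. Hornung and R. Moser, \emph{Energy identity for intrinsically biharmonic maps in four dimensions}, Anal. PDE 5 (2012), 61--80.

\bibitem{JLS} J. Jendrej, A. Lawrie and W. Schlag, \emph{Continuous in time bubble decomposition for the harmonic map heat flow}, Forum Math. Pi 13 (2025), Paper No. e4.

\bibitem{La} T. Lamm, \emph{Heat flow for extrinsic biharmonic maps with small initial energy}, Ann. Global Anal. Geom. 26 (2004), 369--384.

\bibitem{LR} T. Lamm and T. Rivi\`ere, \emph{Conservation laws for fourth order systems in four dimensions}, Comm. Partial Differential Equations 33 (2008), 245--262.

\bibitem{LaR} P. Laurain and T. Rivi\`ere, \emph{Energy quantization for biharmonic maps}, Adv. Calc. Var. 6 (2013), 191--216.

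\bibitem{LY1} L. Liu and H. Yin, \emph{Neck analysis for biharmonic maps}, arXiv:1312.4600.

\bibitem{LY2} L. Liu and H. Yin, \emph{On the finite time blow-up of biharmonic map flow in dimension four}, arXiv:1401.6274.

\bibitem{Mo} J. D. Moore, \emph{Equivariant embeddings of Riemannian homogeneous spaces}, Indiana Univ. Math. J. 25 (1976), 271--279.

\bibitem{QT} J. Qing and G. Tian, \emph{Bubbling of the heat flows for harmonic maps from surfaces}, Comm. Pure Appl. Math. 50 (1997), 295--310.

\bibitem{RWW} M. Rupflin, A. Waldron and S. Woodward, \emph{Topping's conjecture for solutions of harmonic map flow with isolated bubbles}, arXiv:2610.13746.

\bibitem{Si83} L. Simon, \emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems}, Ann. of Math. (2) 118 (1983), 525--571.

\bibitem{Si96} L. Simon, \emph{Theorems on regularity and singularity of energy minimizing maps}, Birkh\"auser, Basel, 1996.

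\bibitem{St} M. Struwe, \emph{On the evolution of harmonic mappings of Riemannian surfaces}, Comment. Math. Helv. 60 (1985), 558--581.

\bibitem{Tao} T. Tao, \emph{Global regularity of wave maps I. Small critical Sobolev norm in high dimension}, Internat. Math. Res. Notices (2001), no. 6, 299--328.

\bibitem{To} P. Topping, \emph{Winding behaviour of finite-time singularities of the harmonic map heat flow}, Math. Z. 247 (2004), 279--302.

\bibitem{Wal} A. Waldron, \emph{Weighted \L ojasiewicz inequalities and regularity of harmonic map flow}, preprint, 2025.

\bibitem{W04} C. Wang, \emph{Biharmonic maps from $\R^4$ into a Riemannian manifold}, Math. Z. 247 (2004), 65--87.

\bibitem{W07} C. Wang, \emph{Heat flow of biharmonic maps in dimensions four and its application}, Pure Appl. Math. Q. 3 (2007), 595--613.

\bibitem{WZ} C. Wang and S. Zheng, \emph{Energy identity of approximate biharmonic maps to Riemannian manifolds and its application}, J. Funct. Anal. 263 (2012), 960--987.

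\bibitem{Y} Y. Yomdin, \emph{The geometry of critical and near-critical values of differentiable mappings}, Math. Ann. 264 (1983), 495--515.

\bibitem{YC} Y. Yomdin and G. Comte, \emph{Tame geometry with application in smooth analysis}, Lecture Notes in Math. 1834, Springer, Berlin, 2004.

\end{thebibliography}

\end{document}
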